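\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\D}{\mathcal D}
\newcommand{\LL}{\mathcal L}
\newcommand{\Top}{\mathsf{Top}}
\newcommand{\Root}{\mathsf{Root}}
\newcommand{\Stop}{\mathsf{Stop}}
\newcommand{\Next}{\mathsf{Next}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}
\newtheorem*{mainlemma*}{Main Lemma}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{\bf Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Kernels which control the Cauchy transform]{A characterization of the kernels\\ which control the Cauchy transform}
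\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Chunaev, Mateu and Tolsa proved that the singular integral with kernel $(\Re z)^3/|z|^4$ controls the Cauchy transform in $L^2(\mu)$ for every measure $\mu$ with linear growth. We characterize the smooth odd kernels, homogeneous of degree $-1$, which have this property. A kernel has it if and only if compact sets of zero length are null for its energy capacity or, equivalently, its energy bounds the maximal density in the weak $L^2$ sense. As an application, every non-zero kernel with non-negative permutations controls the Cauchy transform, however degenerate the permutations are. This includes kernels supported in arbitrarily narrow double cones.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Theorems}

The subject of this paper is the class of \emph{singular integral operators} (\emph{SIOs}) in the plane which control the Cauchy transform in $L^2$. Chunaev, Mateu and Tolsa \cite{CMT} considered the kernels
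$$
k_t(z):=\frac{(\Re z)^3}{|z|^4}+t\,\frac{\Re z}{|z|^2},\quad t\in\R,\qquad k_\infty(z):=\frac{\Re z}{|z|^2},
$$
and showed that $k_0$, and hence $k_t$ for small $|t|$, belongs to this class. We give a necessary and sufficient condition for an arbitrary smooth odd homogeneous kernel to belong to it.

Some notation is needed first. All \emph{measures} are positive locally finite Borel measures on $\C$, and $B(z,r)$ is an open disc. We put
$$
M\mu(z):=\sup_{r>0}\frac{\mu(B(z,r))}{r}
$$
and say that $\mu$ has \emph{$C_*$-linear growth} if $M\mu\le C_*$ on $\C$. A \emph{kernel} is a $C^\infty$ map $K:\C\setminus\{0\}\to\R^m$ such that $K(sz)=K(z)/s$ for all real $s\ne0$. The truncated SIOs are
$$
T_{K,\varepsilon}f(z):=\int_{|z-\zeta|>\varepsilon}K(z-\zeta)f(\zeta)\,d\mu(\zeta),
$$
and $T_K$ is called \emph{$L^2(\mu)$-bounded} if they are bounded uniformly in $\varepsilon>0$. The Cauchy transform corresponds to $K(z)=1/z$.

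Let us review what is known. For Borel sets $E$ with $0<\mathcal H^1(E)<\infty$, the implication
\begin{equation*}
T_K\text{ \emph{is $L^2(\mathcal H^1\lfloor E)$-bounded}}\quad\Rightarrow\quad E\text{ \emph{is rectifiable}}\tag{$A$}
\end{equation*}
is due to David and L\'eger \cite{L} for $1/z$ and $k_\infty$, after the work of Mattila, Melnikov and Verdera \cite{MMV} on Ahlfors-David regular sets. Chousionis, Mateu, Prat and Tolsa \cite{CMPT1} proved it for $(\Re z)^{2n-1}/|z|^{2n}$. It holds for $k_t$ if $t<-\sqrt2$ or $t>0$, see \cite{Ch,CMT1}. It fails for $t=-1$ and $t=-3/4$, by the examples of Huovinen \cite{H} and of Jaye and Nazarov \cite{JN}.

The main theorem of \cite{CMT} is quantitative. It says that for $K=k_0$ and all finite measures with $C_*$-linear growth,
\begin{equation*}
\sup_{\varepsilon>0}\|T_{k_\infty,\varepsilon}1\|_{L^2(\mu)}\le C\sup_{\varepsilon>0}\|T_{K,\varepsilon}1\|_{L^2(\mu)}+CC_*\sqrt{\mu(\C)}.\tag{$B$}
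\end{equation*}
The proof is based on the \emph{permutations}
\begin{align*}
p_K(z_1,z_2,z_3):={}&K(z_1-z_2)\cdot K(z_1-z_3)+K(z_2-z_1)\cdot K(z_2-z_3)\\
&+K(z_3-z_1)\cdot K(z_3-z_2).
\end{align*}
When $p_K$ is pointwise comparable to the squared Menger curvature, as it is for the vector kernels in \cite{CMPT2}, $(B)$ follows directly by symmetrization. For $k_0$ the permutations are non-negative and the comparability fails only for almost vertical triples. Both facts are used in \cite{CMT}.

Our criterion involves neither permutations nor flatness. Let $\A$ be the class of measures having a bounded, compactly supported density with respect to area. For $\mu\in\A$ the potential $K*\mu$ is continuous, and we define the \emph{energy}
$$
\E_K(\mu):=\int|K*\mu|^2\,d\mu .
$$
The \emph{energy capacity} of a compact set $F$ is
$$
\kappa_K(F):=\inf_{G\supset F,\ G\text{ open}}\ \sup\{\mu(\C):\ \mu\in\A,\ \spt\mu\subset G,\ \E_K(\mu)\le\mu(\C)\}.
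$$
As usual, $\gamma$ stands for analytic capacity and $c^2(\mu)$ for the curvature of $\mu$ (see Section~\ref{s2}).

\begin{theorem}\label{th1}
For any kernel $K$ the following conditions are equivalent.
\begin{enumerate}
\item[(a)] There is $C$ such that $(B)$ holds for all finite measures with $C_*$-linear growth.
\item[(b)] If $\mu$ has linear growth and $T_K$ is $L^2(\mu)$-bounded, then so is the Cauchy transform.
\item[(c)] $\E_K(\mu)\approx c^2(\mu)$ for all $\mu\in\A$.
\item[(d)] $\kappa_K(F)\approx\gamma(F)$ for all compact sets $F$.
\item[(e)] $\kappa_K(F)=0$ for every compact set $F$ with $\mathcal H^1(F)=0$.
\item[(f)] There is $C$ such that $\lambda^2\mu(\{M\mu>\lambda\})\le C\,\E_K(\mu)$ for all $\mu\in\A$ and $\lambda>0$.
\end{enumerate}
\end{theorem}

In this case we say that $K$ \emph{controls the Cauchy transform}. The main point is that (e), or (f), is sufficient. Condition (e) is the analogue for $K$ of Painlev\'e's elementary theorem on sets of zero length, while (d) is the analogue of Tolsa's description of analytic capacity by curvature \cite{T1}. So for every kernel the former implies the latter. Theorem~\ref{th1} also answers, for the energy capacity, a question raised in \cite{CMPT2} for the capacity defined by bounded potentials: which homogeneous kernels give a capacity comparable to $\gamma$?

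Condition (e) can be verified with no lower bound on the permutations other than zero.

\begin{theorem}\label{th2}
Every kernel $K\not\equiv0$ with $p_K\ge0$ controls the Cauchy transform. For real-valued $K$, the condition $p_K\ge0$ holds if and only if the set $\{K\ge1\}$ is convex.
\end{theorem}

For example, Theorem~\ref{th2} applies to kernels of the form $K(x+iy)=f(y/x)/x$, where $1/f:\R\to(0,\infty]$ is convex and $f\not\equiv0$. The choice $f(u)=(1+u^2)^{-n}$ gives $(\Re z)^{2n-1}/|z|^{2n}$, and $n=2$ is the theorem of \cite{CMT}. One may also take $f(u)=\exp(-1/(a^2-u^2))$ for $|u|<a$ and $f(u)=0$ otherwise. Then $K$ vanishes outside a double cone as narrow as we please, and $p_K$ vanishes on an open set of triples. This should be compared with the result of Chang and Tolsa \cite{CT}, where curvature is bounded by a conical energy with a positive kernel.

\begin{remark}
We do not find the set of $t$ for which $k_t$ controls the Cauchy transform in explicit form. Nor do we know whether $(A)$ alone implies the conditions of Theorem~\ref{th1}. The converse implication is in Corollary~\ref{cor2}.
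\end{remark}

\section{Notation and definitions}\label{s2}

\subsection{Constants}
The notation $a\lesssim b$, or $a=O(b)$, means $|a|\le Cb$, and $a\approx b$ means $a\lesssim b\lesssim a$. Constants may depend on the kernels involved and on the constant in (f) when (f) is assumed. Other dependences are indicated. For a disc $D$, $\omega_D$ is the area measure on $D$ normalized to have mass one. The centered Hardy-Littlewood maximal operator with respect to $\mu$ is denoted by $\mathcal M_\mu$.

\subsection{Curvature and permutations}
The Menger curvature $c(z_1,z_2,z_3)$ of three distinct points is the inverse of their circumradius, and $c^2(\mu):=\iiint c^2\,d\mu^3$. By Melnikov's identity \cite{Me}, $p_{1/z}=2p_{k_\infty}=c^2/2$. For $\mu\in\A$, Fubini's theorem gives
\begin{equation}\label{sym}
\E_K(\mu)=\frac13\iiint p_K\,d\mu^3,\qquad \E_{1/z}(\mu)=2\E_{k_\infty}(\mu)=\frac16\,c^2(\mu).
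\end{equation}
Let $\mu$ be compactly supported with $C_*$-linear growth, and put $\mu_\varepsilon:=\mu*\omega_{B(0,\varepsilon)}\in\A$. The size and smoothness of $K$ give $|K*\mu_\varepsilon(z')-T_{K,\varepsilon}1(z)|\lesssim C_*$ for $|z-z'|\le\varepsilon$. Hence
\begin{equation}\label{moll}
\|T_{K,\varepsilon}1\|_{L^2(\mu)}=\E_K(\mu_\varepsilon)^{1/2}+O\big(C_*\sqrt{\mu(\C)}\big).
\end{equation}
Moreover, $\|T_{k_\infty,\varepsilon}1\|^2_{L^2(\mu)}\lesssim c^2(\mu)+C_*^2\mu(\C)$ by \cite{MV}.

For a triple $(z_1,z_2,z_3)$ we denote by $L$ its diameter and by $s_j$ the distance from $z_j$ to the nearest other vertex. The side opposite to $z_j$ has length $L_j$ and direction $\alpha_j\in\R/\pi\mathbb Z$.

\begin{lemma}\label{lemfac}
There is a smooth function $\Phi$ on $(\R/\pi\mathbb Z)^3$ such that
\begin{equation}\label{fac}
p_K=c^2\,\Phi(\alpha_1,\alpha_2,\alpha_3)=4L_3^{-2}\sin^2(\alpha_1-\alpha_2)\,\Phi(\alpha_1,\alpha_2,\alpha_3).
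\end{equation}
In particular $|p_K|\lesssim c^2\le4L^{-2}$. Also, if $|z_j'-z_j|\le\rho_j\le L/10$ and the $z_j'$ are distinct, then
\begin{equation}\label{pert}
|p_K(z_1',z_2',z_3')-p_K(z_1,z_2,z_3)|\lesssim L^{-2}\sum\nolimits_j\min(1,\rho_j/s_j).
\end{equation}
\end{lemma}

\begin{proof}
By continuity we may assume that the points are not collinear. By the law of sines, $z_2-z_3=d\sin(\alpha_2-\alpha_3)e^{i\alpha_1}$, and cyclically, where $d=\pm2/c$. Therefore
$$
p_K=-\frac{c^2}{4}\cdot\frac{\sum_{\rm cyc}K(e^{i\alpha_1})\cdot K(e^{i\alpha_2})\sin(\alpha_1-\alpha_2)}{\sin(\alpha_1-\alpha_2)\sin(\alpha_2-\alpha_3)\sin(\alpha_3-\alpha_1)} .
$$
The numerator is smooth, $\pi$-periodic in each variable and alternating. It thus vanishes where any of the three sines does, and dividing by them one at a time leaves a smooth function. This proves \eqref{fac}. For \eqref{pert}, label the points so that $L_3=L$. The changes in the $\alpha_j$ and in $\log L_3$ are then $O(\sum_j\min(1,\rho_j/s_j))$.
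\end{proof}

For $(\Re z)^{2n-1}/|z|^{2n}$, the bound $p_K\lesssim c^2$ is in \cite{CMPT2}.

\subsection{Non-homogeneous Calder\'on-Zygmund theory}
Put
$$
\|\sigma\|_K:=\sup M\sigma+\sup_{\varepsilon>0}\|T_{K,\varepsilon}\|_{L^2(\sigma)\to L^2(\sigma)}.
$$
We use two known facts about finite measures.
\begin{enumerate}
\item[(CZ1)] (The $T1$ theorem, \cite{NTV} and \cite[Chapter 9]{T2}.) Suppose that $M\sigma\le1$ and that for each square $Q$ and $\varepsilon>0$ there is $a\in\R^m$ with $\int_Q|T_{K,\varepsilon}1-a|^2d\sigma\le\sigma(4Q)$. Then $\|\sigma\|_K\lesssim1$.
\item[(CZ2)] (\cite[Chapter 2]{T2}.) One has $\|\sigma+\sigma'\|_K\lesssim\|\sigma\|_K+\|\sigma'\|_K$, and the norm of $T_{K,\varepsilon}$ on $L^4(\sigma)$ is $O(\|\sigma\|_K)$.
\end{enumerate}

\section{Main Lemma and proofs of Theorems}

Most of the paper is occupied by the proof of the following statement.

\begin{mainlemma*}
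If $K$ satisfies {\rm(f)}, then $c^2(\mu)\lesssim\E_K(\mu)$ for all $\mu\in\A$.
\end{mainlemma*}

\subsection{Two auxiliary lemmas}
The first lemma replaces part of a measure by small, sparse copies of another one, in the spirit of \cite{JN}. Let $\mu=\mu_1+\mu_2$ with $\mu_1,\mu_2\in\A$, and let $\sigma\in\A$ be a probability measure. For each square $Q$ of a grid of mesh $h$, with center $z_Q$, put $m_Q:=\mu_2(Q)$. Let $\sigma_Q$ be the image of $m_Q\sigma$ under $z\mapsto z_Q+m_Qz$, and set $\mu^h:=\mu_1+\sum_Q\sigma_Q\in\A$.

\begin{lemma}\label{lemglue}
For small $h$, $\spt\mu^h$ lies within distance $h$ of $\spt\mu$. For every kernel $K$,
$$
\lim_{h\to0}\E_K(\mu^h)=\E_K(\mu)+\mu_2(\C)\,\E_K(\sigma).
$$
If $\mu_1=0$, then $\sup M\mu^h\le\max(\sup M\mu,\sup M\sigma)+o(1)$.
\end{lemma}

\begin{proof}
Here constants depend on the measures. Since $m_Q\lesssim h^2$, the measure $\sigma_Q$ is supported in $B(z_Q,Ch^2)$, which gives the first claim. Comparing $\sigma_{Q'}$ with $\mu_2\lfloor Q'$ for each $Q'\ne Q$, we get
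$$
K*\mu^h(z)=K*\mu(z)+K*\sigma_Q(z)+O(h\log(1/h)),\qquad z\in Q.
$$
We have $|K*\sigma_Q(z)|\lesssim\min(1,h^2/|z-z_Q|)$, so $\sum_Q\int_Q|K*\sigma_Q|^2d\mu_1\to0$. Also $\E_K(\sigma_Q)=m_Q\E_K(\sigma)$, and $\int K*\sigma_Q\,d\sigma_Q=0$ because $K$ is odd. As $K*\mu$ is uniformly continuous, the formula for the limit follows.

Let $\mu_1=0$. A disc of radius $r\le h/4$ meets at most one $\spt\sigma_Q$, and $\sup M\sigma_Q\le\sup M\sigma$. For $r>h/4$ we have $\mu^h(B(z,r))\le\mu(B(z,r+2h))\le\mu(B(z,r))+Chr$.
\end{proof}

\begin{lemma}\label{lempos}
Let $K\not\equiv0$ and $p_K\ge0$. If $\mu\in\A$ and $\E_K(\mu)\le\mu(\C)$, then there is a measure $\nu\le\mu$ with $\nu(\C)\ge\mu(\C)/2$ and $M\nu\lesssim1$.
\end{lemma}

\begin{proof}
The function
$$
V(x):=\iint p_K(x,y,z)\,d\mu(y)d\mu(z)=|K*\mu(x)|^2+2\int K(y-x)\cdot K*\mu(y)\,d\mu(y)
$$
is continuous and non-negative, and $\int V\,d\mu\le3\mu(\C)$. So $\nu:=\mu\lfloor\{V\le6\}$ has at least half of the mass. Since $p_K\ge0$, we have $\E_K(\nu\lfloor S)\le2\nu(S)$ for all Borel sets $S$.

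After a rotation, $K(i)\ne0$. Choose $a\in(0,1)$ and a vector $e$ so that $e\cdot K(z)\ge1/|z|$ on the upper half of the cone $\mathcal X:=\{|\Re z|\le a|\Im z|\}$. Let $x\in\spt\nu$ and let $S$ be one of the two components of $(x+\mathcal X)\cap\{r\le|z-x|<2r\}$. Expanding $p_K$ as above and using the Cauchy-Schwarz inequality, we obtain
$$
6\ge\iint_{S\times S}p_K(x,y,z)\,d\nu(y)d\nu(z)\ge C^{-1}\Big(\frac{\nu(S)}r\Big)^2-C\,\frac{\nu(S)}{r}.
$$
Thus $\nu(S)\lesssim r$. Summing over dyadic radii gives
\begin{equation}\label{cone}
\nu\big((x+\mathcal X)\cap B(x,r)\big)\lesssim r,\qquad x\in\spt\nu,\ r>0.
\end{equation}

We pass from cones to discs by the classical argument of Besicovitch and Federer, cf.\ \cite[Lemma 15.14]{Ma}. Let $D$ be a disc of radius $r$ and $Y:=D\cap\spt\nu$. For $x\in Y$ put
$$
h(x):=\sup\big\{|\Im(y-x)|:\ y\in Y,\ |\Re(y-x)|\le\tfrac a{10}|\Im(y-x)|\big\}\le2r.
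$$
Then $h(x)>0$ at Lebesgue density points of $Y$, hence $\nu$-a.e.\ on $Y$. For such $x$, take a point $x'$ admitted in the supremum with $|\Im(x'-x)|>h(x)/2$. Let $I_x\subset\R$ be the open interval with center $\Re x$ and radius $ah(x)/10$.

Suppose $y\in Y$ and $\Re y\in I_x$. Then $|\Im(y-x)|\le h(x)$ by the definition of $h(x)$. The horizontal distances from $y$ to $x$ and $x'$ are at most $ah(x)/5$, and one of the vertical distances is at least $h(x)/4$. So $y\in(x+\mathcal X)\cup(x'+\mathcal X)$, and $y$ is within $3h(x)$ of both vertices. By \eqref{cone}, $\nu(\{y\in Y:\Re y\in I_x\})\lesssim|I_x|$. Covering the centers of the intervals $I_x$ by a subfamily with bounded overlap, we conclude that $\nu(D)\lesssim r$.
\end{proof}

\subsection{Proof of Theorem~\ref{th1}}
We prove that (c)$\Rightarrow$(d)$\Rightarrow$(e)$\Rightarrow$(f)$\Rightarrow$(c) and that (c)$\Rightarrow$(a)$\Rightarrow$(b)$\Rightarrow$(c). Note that $\E_K(\mu)\lesssim c^2(\mu)$ always holds, by Lemma~\ref{lemfac}.

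\smallskip
(c)$\Rightarrow$(d). By (c) and homogeneity, $\kappa_K\approx\kappa_{k_\infty}$. Tolsa's theorem \cite{T1} states that
$$
\gamma(F)\approx\sup\{\mu(F):\ \spt\mu\subset F,\ M\mu\le1,\ c^2(\mu)\le\mu(F)\}.
$$
For such $\mu$, \eqref{moll} gives $\E_{k_\infty}(\mu_\varepsilon)\lesssim\mu(F)$, so $\gamma\lesssim\kappa_{k_\infty}$. Conversely, let $\mu\in\A$ and $\E_{k_\infty}(\mu)\le\mu(\C)$. Lemma~\ref{lempos} and the same theorem give $\mu(\C)\lesssim\gamma(\spt\mu)$. Since $\gamma$ is outer regular, $\kappa_{k_\infty}\lesssim\gamma$.

\smallskip
(d)$\Rightarrow$(e) is Painlev\'e's theorem, and (f)$\Rightarrow$(c) is Main Lemma.

\smallskip
(e)$\Rightarrow$(f). Suppose that (f) fails, and let $\varepsilon>0$. There are a probability measure $\sigma\in\A$ and $\lambda>0$ with $\E_K(\sigma)<\varepsilon^3\lambda^2\sigma(\{M\sigma>\lambda\})$. Dilating the plane, we may assume $\lambda=1/\varepsilon$. By the Besicovitch covering theorem, there are finitely many discs $B_i$ with bounded overlap and radii $r_i<\varepsilon\sigma(B_i)$ whose union $H$ covers at least half of the $\sigma$-measure of $\{M\sigma>\lambda\}$. With $p:=\sigma(H)>0$, we get
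$$
\E_K(\sigma)\le2\varepsilon p,\qquad \sum\nolimits_ir_i\lesssim\varepsilon p.
$$

Let $\mu\in\A$ be a probability measure supported in an open set $G$. Apply Lemma~\ref{lemglue} repeatedly with this $\sigma$, starting with $\mu_1=0$. After each step, add the new copies of $\sigma\lfloor H$ to $\mu_1$ and let the copies of $\sigma\lfloor H^c$ form the new $\mu_2$. After $n$ steps $\mu_2$ has mass $(1-p)^n$. Once this is less than $\varepsilon$, apply the lemma a last time with $\omega_{B(0,1)}$ in place of $\sigma$. Note that $p\sum_{n\ge0}(1-p)^n=1$. So, if the meshes are small enough, we obtain a probability measure $\mu'\in\A$ with
$$
\spt\mu'\subset G,\qquad\E_K(\mu')\le\E_K(\mu)+C\varepsilon,
$$
whose support is covered by open discs with sum of radii at most $C\varepsilon$.

Use this successively with $\varepsilon=2^{-j}$. We obtain probability measures in $\A$ with uniformly bounded energies, supported in bounded open sets $G_j$, where $\overline{G_{j+1}}\subset G_j$ and $G_j$ is covered by discs with sum of radii at most $C2^{-j}$. The compact set $F:=\bigcap_j\overline{G_j}$ has zero length, and each of its neighbourhoods contains some $G_j$. Hence $\kappa_K(F)>0$, and (e) fails.

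\smallskip
(c)$\Rightarrow$(a). For compactly supported $\mu$, \eqref{moll} gives $(B)$ for each fixed $\varepsilon$, without the suprema. The general case follows by restricting $\mu$ to large discs and passing to the limit.

\smallskip
(a)$\Rightarrow$(b). It suffices to show that $\|\mu\|_{1/z}\lesssim1$ when $\mu$ has compact support and $\|\mu\|_K\le1$. For a square $Q$, apply (a), \eqref{sym} and \eqref{moll} to $\mu\lfloor4Q$. This gives $\int_Q|T_{1/z,\varepsilon}\chi_{4Q}|^2d\mu\lesssim\mu(4Q)$. The oscillation of $T_{1/z,\varepsilon}\chi_{\C\setminus4Q}$ on $Q$ is $O(1)$, so (CZ1) applies.

\smallskip
(b)$\Rightarrow$(c). First, $\|\sigma\|_{k_\infty}\lesssim\|\sigma\|_K$ for $\sigma\in\A$. Otherwise there are $\sigma_j\in\A$ with $\|\sigma_j\|_K\le1$ and $\|\sigma_j\|_{k_\infty}\to\infty$. These quantities are unchanged by translations, and by scaling lengths and mass by a common factor. We may thus assume that $\sigma_j$ is supported in $B(3j,1)$ and has mass at most $2^{-j}$. Then $\sum_j\sigma_j$ contradicts (b), because $K$ is bounded on $|z|\ge1$.

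Now Lemma~\ref{lemlev} below, which does not use (f), applies with $K'=k_\infty$ and gives
\begin{equation}\label{witherr}
c^2(\mu)\lesssim\E_K(\mu)+\int(M\mu)^2d\mu,\qquad\mu\in\A.
\end{equation}
Let $\sigma\in\A$ be a probability measure. Starting from $\sigma$, apply Lemma~\ref{lemglue} $N-1$ times with $\mu_1=0$. We get a probability measure $\mu\in\A$ with
$$
\E_K(\mu)\le N\E_K(\sigma)+1,\qquad c^2(\mu)\ge Nc^2(\sigma)-1,\qquad M\mu\le\sup M\sigma+1.
$$
Insert it in \eqref{witherr} and let $N\to\infty$. This gives $c^2(\sigma)\lesssim\E_K(\sigma)$. \qed

\subsection{Proof of Theorem~\ref{th2}}
Let $\mu\in\A$ satisfy $\E_K(\mu)\le\mu(\C)$ and be supported in a union of discs of radii $r_i$. Lemma~\ref{lempos} gives $\mu(\C)\lesssim\sum_ir_i$. Hence (e) holds.

Now let $K$ be real-valued. If $a_1,a_2,a_3$ are the sides of a triple, oriented so that their sum is zero, then $p_K=-\sum_{i<j}K(a_i)K(a_j)$. This is non-negative unless two of the values $K(a_i)$ are non-zero and of the same sign. Since $K$ is odd, $p_K\ge0$ is therefore equivalent to
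$$
K(a+b)\big(K(a)+K(b)\big)\ge K(a)K(b)\qquad\text{whenever }K(a),K(b)>0 .
$$
This says that $\{K>0\}$ is a convex cone on which the $1$-homogeneous function $1/K$ is subadditive. That is equivalent to the convexity of $\{K\ge1\}$. \qed

\section{Other corollaries}

The perturbation argument of \cite{CMT1,CMT} takes the following form.

\begin{corollary}\label{cor1}
Let $K$ control the Cauchy transform and let $K'$ be any kernel with values in the same space. Then $K+tK'$ controls the Cauchy transform for all small $|t|$.
\end{corollary}

Indeed, $\E_{K+tK'}^{1/2}\ge\E_K^{1/2}-|t|\,\E_{K'}^{1/2}$, and $\E_{K'}(\mu)\lesssim c^2(\mu)\lesssim\E_K(\mu)$. In particular, the real $t$ for which $k_t$ fails (b) form a compact set. By Theorem~\ref{th1}, they are exactly the $t$ for which some compact set of zero length has positive capacity $\kappa_{k_t}$.

\begin{corollary}\label{cor2}
Let $K$ control the Cauchy transform; for instance, let $K\not\equiv0$ and $p_K\ge0$. Then $(A)$ holds. Moreover, an Ahlfors-David regular measure $\mu$ for which $T_K$ is $L^2(\mu)$-bounded is uniformly rectifiable.
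\end{corollary}

This follows from (b) and the corresponding theorems for the Cauchy transform \cite{L,MMV}. For $(A)$, one first splits $E$, up to a null set, into countably many pieces on which $\mathcal H^1$ has linear growth.

\section{Plan of the proof of Main Lemma}

Condition (f) gives a lower bound for the energy at a single peak of the density, whereas curvature accumulates over many scales. We bridge the gap by applying (f) to modifications of the measure.

In Section~\ref{s6} we multiply the measure by slowly varying weights and improve (f) to a strong type inequality. In Section~\ref{s7} we treat measures whose density is roughly constant over a range of scales. We create a peak of density at a prescribed depth by a deformation which rescales clusters of the support at a small rate $\eta$. Averaged over the depth, the gain in (f) is of order $\eta$ and the cost in energy is of order $\eta^2$. In both sections the quadratic cost has the same origin as in the IMS localization formula \cite{CFKS}.

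In Section~\ref{s8} we show that the energy is almost additive over any decomposition of the David-Mattila lattice into trees. In Section~\ref{s9} we stop when the density falls far below its running maximum. The strong type inequality then gives a packing condition, and Section~\ref{s7} applies to each tree. Corona decompositions on this lattice are used in \cite{AT,CMT}. Approximating measures for trees go back to work on Riesz transforms such as \cite{ENV,DT}, and our dominant cubes are a variant of the $\mathcal P$-doubling cubes of \cite{DT}.

\section{From the weak type to the strong type inequality}\label{s6}

Fix a kernel $K$ and a non-zero $\mu\in\A$. Put $T_*:=\sup_\varepsilon|T_{K,\varepsilon}1|$ and $U:=\max(M\mu,T_*)$. The function $U$ is lower semicontinuous and tends to zero at infinity. On $\spt\mu$ it is bounded above and away from zero. Set
$$
A_j:=\{2^{j-1}<U\le2^j\},\qquad\mu_j:=\mu\lfloor A_j,\qquad e_j:=4^j\mu(A_j).
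$$
The next two lemmas are versions of Cotlar's inequality and of the Nazarov-Treil-Volberg theorem on suppressed operators (see \cite[Chapters 2 and 5]{T2}). We include short proofs.

\begin{lemma}\label{lemcot}
$\sum_je_j\approx\int U^2d\mu\lesssim\E_K(\mu)+\int(M\mu)^2d\mu$.
\end{lemma}

\begin{proof}
Let $x\in\spt\mu$ and $\varepsilon>0$. Let $r$ be the first of the radii $4^j\varepsilon$, $j\ge0$, for which $B:=B(x,4r)$ satisfies $\mu(B)\le16\mu(B(x,r))$. The densities at the preceding radii grow geometrically, so $|T_{K,\varepsilon}1(x)-T_{K,r}1(x)|\lesssim M\mu(x)$. Take a $1/r$-Lipschitz function $\varphi$ with $\chi_{B(x,r)}\le\varphi\le\chi_{B(x,2r)}$. By antisymmetry,
$$
\Big|\int\varphi\,K*(\mu\lfloor B)\,d\mu\Big|\lesssim\frac{\mu(B)^2}r\lesssim M\mu(x)\int\varphi\,d\mu .
$$
On $B(x,2r)$ we have $K*(\mu\lfloor B^c)=T_{K,r}1(x)+O(M\mu(x))$. Averaging $K*\mu$ against $\varphi\,d\mu$ thus gives $T_*(x)\lesssim M\mu(x)+\mathcal M_\mu(K*\mu)(x)$, and the lemma follows.
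\end{proof}

\begin{lemma}\label{lemsup}
$\|\mu\lfloor\{U\le\lambda\}\|_K\lesssim\lambda$ for all $\lambda>0$.
\end{lemma}

\begin{proof}
We may take $\lambda=1$. Let $G:=\{U\le1\}$ and $d(z):=\dist(z,G)$. Form a measure $\sigma$ by moving each $y\notin G$ to a point $y'$ uniformly distributed in $B(y,d(y)/4)$, and leaving $G$ fixed. Then $\sigma\lfloor G=\mu\lfloor G$. We have $d(y')\approx d(y)$, and $|y'-g|\approx|y-g|$ for all $g\in G$. It follows that $M\sigma\lesssim1$ on $G$ and that $\sigma$ has density $O(1/d(z))$ at $z\notin G$. Hence
\begin{equation}\label{gr}
\sigma(B(z,r))\lesssim r\min(1,r/d(z)),\qquad z\in\C,\ r>0.
\end{equation}
Consider the operator
$$
\mathcal Nf(x):=\int\frac{d(y)f(y)}{(d(y)+|x-y|)^2}\,d\sigma(y).
$$
By \eqref{gr} its adjoint is dominated by $C\mathcal M_\sigma$, so it is bounded on $L^2(\sigma)$.

We check (CZ1) for $\sigma$, up to a constant. Let $Q$ be a square of side $\ell$. The truncations at levels $\varepsilon\ge\ell$ have oscillation $O(1)$ on $Q$. So it suffices to prove that
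\begin{equation}\label{loc}
\Big|\int_{\varepsilon<|x-y|\le\ell}K(x-y)\,d\sigma(y)\Big|\lesssim1+\mathcal N\chi_{4Q}(x),\qquad x\in Q,\ \varepsilon<\ell.
\end{equation}
By \eqref{gr}, the region $|x-y|\le10d(x)$ contributes $O(1)$, so we may assume $\varepsilon\ge10d(x)$. Then $x$ can be replaced by a nearest point $g\in G$, with error $O(1)$. The corresponding integral against $\mu$ is at most $2T_*(g)\le2$ in modulus. Passing from $y$ to $y'$ changes it by $O(1)$, from the two truncations, plus at most
$$
C\int_{\varepsilon<|g-y'|\le\ell}\frac{d(y')}{|g-y'|^2}\,d\sigma(y').
$$
Here $y'\in4Q$ and $|g-y'|\approx d(y')+|x-y'|$, so \eqref{loc} follows.
\end{proof}

\begin{lemma}\label{lemlev}
Let $K'$ be a kernel with $\|\sigma\|_{K'}\lesssim\|\sigma\|_K$ for all $\sigma\in\A$; for example, $K'=K$. Then
\begin{equation}\label{decay}
\|K'*\mu_k\|_{L^2(\mu_j)}^2\lesssim2^{-|j-k|/2}(e_j+e_k).
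\end{equation}
Consequently, $\E_{K'}(\mu)\lesssim\E_K(\mu)+\int(M\mu)^2d\mu$.
\end{lemma}

\begin{proof}
The measure $\sigma_j:=2^{-j}\mu_j$ has mass $8^{-j}e_j$. By Lemma~\ref{lemsup} and (CZ2), $T_{K'}$ has norm $O(1)$ on $L^2(\sigma_j+\sigma_k)$ and on $L^4(\sigma_j+\sigma_k)$. The left side of \eqref{decay} equals $2^{2k+j}\int|K'*\sigma_k|^2d\sigma_j$. By the $L^2$ bound, this is $O(2^{j-k}e_k)$. By the $L^4$ bound and H\"older's inequality, it is at most
$$
C\,2^{2k+j}(8^{-j}e_j)^{1/2}(8^{-k}e_k)^{1/2}=C\,2^{(k-j)/2}(e_je_k)^{1/2}.
$$
Use the first estimate for $j\le k$ and the second for $j>k$. The last assertion follows by summation and Lemma~\ref{lemcot}.
\end{proof}

\begin{lemma}\label{lemstrong}
If $K$ satisfies {\rm(f)}, then $\int(M\mu)^2d\mu\lesssim\E_K(\mu)$ for all $\mu\in\A$.
\end{lemma}

\begin{proof}
Let $\psi$ be $1$-Lipschitz with $\chi_{[-1,1]}\le\psi\le\chi_{[-2,2]}$, and let $N$ be a large integer. For $i\in\mathbb Z$ let $w_i$ be the function equal to $w_{ij}:=\psi((j-i)/N)$ on $A_j$. On $A_j$,
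$$
K*(w_i\mu)=w_{ij}\,K*\mu+\sum\nolimits_k(w_{ik}-w_{ij})\,K*\mu_k .
$$
We have $\sum_iw_{ij}^2\lesssim N$ and $\sum_i|w_{ik}-w_{ij}|^2\lesssim|j-k|^2/N$. Minkowski's inequality and \eqref{decay} give
\begin{equation}\label{windows}
\sum_i\E_K(w_i\mu)\lesssim N\E_K(\mu)+\frac1N\sum_j\Big(\sum_k|j-k|\,\|K*\mu_k\|_{L^2(\mu_j)}\Big)^2\lesssim N\E_K(\mu)+\frac1N\sum_je_j.
\end{equation}

Let $Z_i:=\{U>2^{i+N}\}$. If $M\mu(x)>2^i$, take $B=B(x,r)$ with $\mu(B)>2^ir$. Then $M\mu>2^{i-1}$ on $B$, so $w_i=1$ on $B\setminus Z_i$. Therefore one of three things happens: $x\in Z_i$; or $\mathcal M_\mu\chi_{Z_i}(x)\ge1/2$; or $w_i(x)=1$ and $M(w_i\mu)(x)>2^{i-1}$. Applying (f) to $w_i\mu$, we obtain
$$
4^i\mu(\{M\mu>2^i\})\lesssim\E_K(w_i\mu)+4^i\mu(Z_i).
$$
Sum over $i$, and use \eqref{windows} and Lemma~\ref{lemcot}:
$$
\int(M\mu)^2d\mu\lesssim N\E_K(\mu)+\Big(\frac1N+4^{-N}\Big)\Big(\E_K(\mu)+\int(M\mu)^2d\mu\Big).
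$$
The integral is finite, so it can be absorbed when $N$ is large enough.
\end{proof}

\section{Deformation of measures with regular density}\label{s7}

\begin{lemma}\label{lemreg}
Let $K$ satisfy {\rm(f)} and let $\Lambda\ge1$. Let $X\subset\C$ be a finite set with $\diam X\le1$. Let $D_x=B(x,\rho_x)$, $x\in X$, be discs with $\rho_x\le1$ and $|x-y|\ge100\rho_x$ for $y\in X\setminus\{x\}$. Suppose that $\nu=\sum_xm_x\omega_{D_x}$ satisfies $M\nu\le\Lambda$ and
\begin{equation}\label{low}
\nu(B(x,r))\ge r/\Lambda\qquad\text{for }x\in X,\quad\Lambda\rho_x\le r\le1.
\end{equation}
Then $c^2(\nu)\le C(\Lambda)\,(\E_K(\nu)+1)$.
\end{lemma}

The proof takes up the whole section. Constants here may depend on $\Lambda$, but not on the parameters $\eta$ and $s$ introduced below. Note that $\nu(\C)\lesssim1$. The letters $z,w$ denote points of $\bigcup_xD_x$, and $\rho(z):=\rho_x$ for $z\in D_x$.

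\subsection{A spanning tree}
Run through $X$ in order of non-decreasing $\rho_x$, and keep $x$ if $B(x,\Lambda\rho_x)$ is disjoint from the corresponding discs of the points already kept. Let $Y$ be the set of kept points. At most one of them has $\Lambda\rho_y>1$, so \eqref{low} gives
\begin{equation}\label{radii}
\sum\nolimits_{y\in Y}\rho_y\lesssim1.
\end{equation}
To each $z\in D_x$ we can assign a point $z^*\in Y$, depending only on $x$, with $|z-z^*|\le3\Lambda\rho(z)$.

Let $\Gamma$ be a Euclidean minimal spanning tree of $Y$, and let $\LL$ be its length. For $y,y'\in Y$, let $u(y,y')$ be the least $r\ge0$ such that $y$ and $y'$ are joined by a chain in $Y$ with steps at most $r$. Put
$$
q(z,w):=\frac{u(z^*,w^*)+\rho(z)+\rho(w)}{|z-w|}
$$
if $z$ and $w$ lie in different discs, and $q(z,w):=0$ otherwise. The separation of the discs gives $q\lesssim1$.

\begin{lemma}\label{lemtree}
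$\displaystyle c^2(\nu)+\iint\frac{q(z,w)^2}{|z-w|}\,d\nu(z)d\nu(w)\lesssim1+\LL$.
\end{lemma}

\begin{proof}
With infima over lines $\Pi$, define
$$
\beta_\nu(z,r)^2:=\inf_\Pi\frac1{r^3}\int_{B(z,r)}\dist(w,\Pi)^2d\nu(w),\qquad\beta_\Gamma(z,r):=\inf_\Pi\sup_{\zeta\in\Gamma\cap B(z,r)}\frac{\dist(\zeta,\Pi)}r.
$$
Since $\nu$ has linear growth, the theorem of Azzam and Tolsa \cite{AT} gives
$$
c^2(\nu)\lesssim\nu(\C)+\iint_0^\infty\beta_\nu(z,r)^2\,\frac{\nu(B(z,r))}r\,\frac{dr}r\,d\nu(z).
$$
The ranges $r\le\rho(z)$ and $r\ge1$ contribute $O(1)$, because there $\nu(B(z,r))/r$ is $O(r/\rho(z))$ and $O(1/r)$, respectively. If $r>\rho(z)$, every $w\in B(z,r)$ has $\rho(w)\le r$. Comparing $w$ with $w^*\in\Gamma$, we get
$$
\beta_\nu(z,r)^2\lesssim\beta_\Gamma(z,4\Lambda r)^2+r^{-3}\int_{B(z,r)\cap\{\rho\le r\}}\rho(w)^2\,d\nu(w).
$$
The second term contributes $O(1)$, by Fubini's theorem and linear growth. For the first we use Jones' theorem \cite{J}: $\sum_Q\beta_\Gamma(3Q)^2\ell(Q)\lesssim\LL$, where $Q$ runs over the dyadic squares, $\ell(Q)$ is the side length, and $\beta_\Gamma(3Q)$ is defined as for discs. As $\nu(Q)\lesssim\ell(Q)$, the first term contributes $O(\LL)$.

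In the double integral, the terms $\rho(z)$ and $\rho(w)$ contribute $O(1)$ by linear growth. To handle $u$, we use a theorem of Levcopoulos and Lingas \cite{LL}. It provides a straight-line graph with vertex set $Y$ and total length $O(\LL)$ in which any $y,y'\in Y$ are joined by a path of length $O(|y-y'|)$. If $z^*\ne w^*$, the longest edge $e$ of such a path from $z^*$ to $w^*$ satisfies $u(z^*,w^*)\le|e|\lesssim|z-w|$. It lies within $C|z-w|$ of both $z$ and $w$. Hence
$$
\iint\frac{u(z^*,w^*)^2}{|z-w|^3}\,d\nu(z)d\nu(w)\lesssim\sum_e|e|^2\sum_{k:\,2^k\gtrsim|e|}2^{-3k}\,2^{2k}\lesssim\sum_e|e|\lesssim\LL.\qedhere
$$
\end{proof}

\subsection{Clusters and depth}
For $j\ge0$, let $\mathcal F_j$ be the family of classes of the equivalence relation $u\le2^{-j}$ on $Y$. The number of edges of $\Gamma$ longer than $r$ is one less than the number of classes of $u\le r$. Integrating in $r$ gives
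\begin{equation}\label{kruskal}
\LL\le\sum\nolimits_{j\ge0}2^{-j}\,\#\mathcal F_j .
\end{equation}
Choose a point in each $F\in\mathcal F_j$. Let $F_j(z)\in\mathcal F_j$ be the class of $z^*$, let $x_j(z)$ be its chosen point, and put
$$
\delta_j(z):=\frac{1}{1+2^j\diam F_j(z)},\qquad b_j(z):=\sum_{0\le i<j}\delta_i(z).
$$
Call $j\ge0$ \emph{active} for $z$ if $2^{-j}\ge\rho(z)$. For active $j$,
\begin{equation}\label{shift}
\delta_j(z)\,|z-x_j(z)|\lesssim2^{-j}.
\end{equation}
The \emph{depth} $b(z,r)$ is the sum of $\delta_j(z)$ over the active $j$ with $2^{-j}\ge r$. Clearly
\begin{equation}\label{blip}
|b(z,r)-b(z,r')|\le1+|\log_2(r/r')|.
\end{equation}
Finally, set $b(z):=b(z,2\Lambda\rho(z))$.

\begin{lemma}\label{lemdepth}
$\LL\lesssim1+\int b\,d\nu$.
\end{lemma}

\begin{proof}
By \eqref{radii}, the classes $F\in\mathcal F_j$ containing a point $y$ with $\rho_y>2^{-j}/(10\Lambda^2)$ contribute $O(1)$ in total to \eqref{kruskal}. Let $F\in\mathcal F_j$ be any other class, and put $r:=2^{-j}/(10\Lambda)$. For $y\in F$, \eqref{low} gives $\nu(B(y,r))\gtrsim2^{-j}$. Each $z\in B(y,r)$ has $\rho(z)\le r$ and $|z^*-y|\le2^{-j}$. Thus $F_j(z)=F$, and $\delta_j(z)$ is one of the terms of $b(z)$.

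Since $F$ is connected by steps of length at most $2^{-j}$, it contains at least $C^{-1}(1+2^j\diam F)$ points which are $2^{-j}$-separated. The discs $B(y,r)$ around them are disjoint. So the pair $(j,F)$ contributes at least $C^{-1}2^{-j}$ to $\int b\,d\nu$, and the lemma follows from \eqref{kruskal}.
\end{proof}

\subsection{The deformation}
Let $0<\eta<1/10$ be small and let $s\in\R$. With $g(t):=\cosh(\eta t-s)$, define
$$
\phi_s(z):=g(0)z+\sum_{j\text{ active for }z}\big(g(b_{j+1}(z))-g(b_j(z))\big)\,(z-x_j(z)).
$$
On each $D_x$ this is a dilation followed by a translation. So the image $\nu_s$ of $\nu$ under $\phi_s$ belongs to $\A$.

\begin{lemma}\label{lemdef}
For $z\ne w$ there are $\xi=\xi(z,w)\in\R$ and $v=v(z,w)\in\C$, symmetric in $z,w$ and independent of $\eta$ and $s$, such that $|v|\lesssim q(z,w)$,
\begin{equation}\label{expand}
\frac{\phi_s(z)-\phi_s(w)}{z-w}=\cosh(\eta\xi-s)\Big(1+\eta\,v\tanh(\eta\xi-s)+O\big(\eta^2q(z,w)\big)\Big),
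\end{equation}
and
\begin{equation}\label{xi}
|\xi(z,w)-b(z,|z-w|)|\lesssim1.
\end{equation}
In particular, $\phi_s$ is injective for small $\eta$.
\end{lemma}

\begin{proof}
Let $k$ be the first index which is inactive for $z$ or for $w$, or for which $F_k(z)\ne F_k(w)$. Put $\xi:=b_k(z)=b_k(w)$. In $\phi_s(z)-\phi_s(w)$, the first term and the terms with $j<k$ telescope to $g(\xi)(z-w)$. If $z$ and $w$ lie in the same disc, there are no other terms. Then we take $v=0$, and \eqref{xi} holds because $|z-w|\le2\rho(z)$.

Otherwise $2^{-k}\le q(z,w)|z-w|$. For active $j\ge k$, the mean value theorem gives some $0\le h\le\eta(j-k+1)$ with
$$
g(b_{j+1})-g(b_j)=\eta\,\delta_j\sinh(\eta\xi-s+h)=\eta\,\delta_j\,g(\xi)\big(\tanh(\eta\xi-s)+O(he^h)\big).
$$
In view of \eqref{shift}, summing over $j\ge k$ gives \eqref{expand}, with
$$
v:=\frac1{z-w}\Big(\sum_{j\ge k}\delta_j(z)(z-x_j(z))-\sum_{j\ge k}\delta_j(w)(w-x_j(w))\Big)=O(q(z,w)).
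$$
Each sum here runs over the indices active for the point concerned.

It remains to prove \eqref{xi}. Since $2^{-k}\lesssim|z-w|$, only $O(1)$ indices $j\ge k$ have $2^{-j}\ge|z-w|$. If $j<k$, both points lie within $C2^{-j}$ of $F_j(z)$, so $\delta_j(z)\lesssim2^{-j}/|z-w|$. Hence the terms with $j<k$ and $2^{-j}<|z-w|$ have sum $O(1)$.
\end{proof}

\begin{lemma}\label{lemcost}
For small $\eta$, $\displaystyle\int_\R\E_K(\nu_s)\,ds\le2\E_K(\nu)+C\eta^2(1+\LL)$.
\end{lemma}

\begin{proof}
Take a triple, labelled so that $L_3=L$. Let $\xi_i,v_i,q_i$ be the quantities attached to its $i$-th side, and put
$$
t:=\eta\xi_3-s,\qquad W:=\sum\nolimits_iq_i\log(2L/L_i).
$$
Any two sides share a vertex, so \eqref{xi} and \eqref{blip} give $|\xi_i-\xi_3|\lesssim\log(2L/L_i)$. Thus $\tanh(\eta\xi_i-s)=\tanh t+O(\eta\log(2L/L_i))$.

Let $\alpha_i'$ be the directions of the sides of the image triple. Write the length of its third side as $e^hL\cosh t$. By \eqref{expand}, the vector $\Delta:=(\alpha'-\alpha,h)\in\R^4$ satisfies
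$$
\Delta=\eta\tanh t\cdot(\Im v_1,\Im v_2,\Im v_3,\Re v_3)+O(\eta^2W),\qquad|\Delta|\lesssim\eta\min(1,W).
$$
Put $H(\alpha,h):=4e^{-2h}\sin^2(\alpha_1-\alpha_2)\Phi(\alpha)$. By \eqref{fac}, the value of $p_K$ on the image triple is
$$
p_K\circ\phi_s=\frac{H(\alpha',h)}{L^2\cosh^2t}.
$$
We have $|\nabla H(\alpha,0)|\lesssim|\sin(\alpha_1-\alpha_2)|=Lc/2$, and the second derivatives of $H$ are bounded for $|h|\le1$. Taylor's formula gives
$$
p_K\circ\phi_s=\frac1{\cosh^2t}\Big(p_K+\eta\,\Xi\tanh t+O\big(\eta^2(c^2+W^2L^{-2})\big)\Big),
$$
where $\Xi$ does not depend on $s$. The middle term is odd in $t$. Hence
\begin{equation}\label{avg}
\int_\R p_K\circ\phi_s\,ds=2p_K+O\big(\eta^2(c^2+W^2L^{-2})\big).
\end{equation}

Integrate \eqref{avg} against $\nu^3$. Fubini's theorem applies, since $|p_K\circ\phi_s|\lesssim(L\cosh t)^{-2}$ and $L^{-2}\in L^1(\nu^3)$. For a fixed side, linear growth shows that the integral of $L^{-2}\log^2(2L/L_i)$ over the opposite vertex is $O(1/L_i)$. Therefore
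$$
\iiint W^2L^{-2}\,d\nu^3\lesssim\iint\frac{q(z,w)^2}{|z-w|}\,d\nu(z)d\nu(w),
$$
and Lemma~\ref{lemtree} completes the proof.
\end{proof}

\subsection{Proof of Lemma~\ref{lemreg}}
Let $z\in D_x$ and $0<s\le\eta b(z)$. Since $\delta_j\le1$, there is a dyadic $r\in[2\Lambda\rho(z),1]$ with $|\eta b(z,r)-s|\le\eta$. For $w\in B(z,r)$ and small $\eta$, \eqref{expand}, \eqref{xi} and \eqref{blip} give
$$
|\phi_s(z)-\phi_s(w)|\lesssim\Big(\frac r{|z-w|}\Big)^{C\eta}|z-w|\le r.
$$
Also $\nu(B(z,r))\ge\nu(B(x,r/2))\gtrsim r$, by \eqref{low}. Hence $M\nu_s(\phi_s(z))\gtrsim1$.

Applying (f) to $\nu_s$, we get $\nu(\{\eta b\ge s\})\lesssim\E_K(\nu_s)$ for all $s>0$. Integrate in $s$ and use Lemmas~\ref{lemdepth} and~\ref{lemcost}:
$$
\eta\LL\lesssim1+\eta\int b\,d\nu\lesssim1+\E_K(\nu)+\eta^2\LL.
$$
Fixing $\eta$ small enough gives $\LL\lesssim1+\E_K(\nu)$. It remains to apply Lemma~\ref{lemtree}. \qed

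\section{The David-Mattila lattice and approximating measures}\label{s8}

From now on $\mu\in\A$ is fixed and non-zero. By scaling, we assume that $E:=\spt\mu$ has diameter less than $1$.

\begin{lemma}[{\cite[Theorem 3.2]{DM}}]\label{lemDM}
Let $C_0>1$ and $A_0>5000C_0$. There are nested Borel partitions $\D_k$, $k\ge0$, of $E$ such that each $Q\in\D_k$ has the following properties, where $\ell(Q):=A_0^{-k}$.
\begin{itemize}
\item There is a disc $B(Q)=B(z_Q,r(Q))$ with $z_Q\in Q$, $\ell(Q)\le r(Q)\le C_0\ell(Q)$ and $E\cap B(Q)\subset Q\subset28B(Q)$.
\item Let $N(Q,s)$ be the set of points of $Q$ at distance less than $s\ell(Q)$ from $E\setminus Q$, together with the points of $E\setminus Q$ at distance less than $s\ell(Q)$ from $Q$. Then $\mu(N(Q,A_0^{-i}))\le(C^{-1}C_0^{-7}A_0)^{-i}\mu(90B(Q))$ for integers $i\ge0$, with $C$ absolute.
\item Either $\mu(100B(Q))\le C_0\mu(B(Q))$, and then $Q$ is called \emph{doubling}, or $r(Q)=\ell(Q)$ and $\mu(100B(Q))\le C_0^{-l}\mu(100^{l+1}B(Q))$ for all integers $l\ge1$ with $100^l\le C_0$.
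\end{itemize}
\end{lemma}

Fix $C_0=100^l$ and $A_0=C_0^{100}$, with a large absolute integer $l\ge200$. Cubes of different generations are regarded as different, and $Q\subset P$ means that $Q$ is $P$ or a descendant of $P$. The parent of $Q$ is $\widehat Q$, and $\D_0=\{R_0\}$. Put $B_Q:=100B(Q)$, so that $B_Q\subset B_{\widehat Q}$, and let $\Theta(Q):=\mu(B_Q)/\ell(Q)$. With our choice of constants,
\begin{gather}
\mu(N(Q,s))\lesssim s^{9/10}\mu(B_Q),\qquad0<s\le1,\label{thin}\\
\Theta(Q)\le A_0^{-1}\Theta(\widehat Q)\qquad\text{if $Q$ is not doubling.}\label{nd}
\end{gather}
For \eqref{nd}, note that $100^{l+1}B(Q)\subset B_{\widehat Q}$ and $C_0^{-l}\le A_0^{-2}$. The cube $R_0$ is doubling.

We work with the regularized density
$$
\theta(Q):=\max_{P\supset Q}\Big(\frac{\ell(Q)}{\ell(P)}\Big)^{1/4}\Theta(P).
$$
It satisfies $A_0^{-1/4}\theta(\widehat Q)\le\theta(Q)\le A_0\theta(\widehat Q)$ and
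\begin{equation}\label{tail}
\mu(B(x,r))\lesssim\theta(Q)\,r\,(r/\ell(Q))^{1/4},\qquad x\in Q,\ r\ge\ell(Q).
\end{equation}
Call $Q$ \emph{dominant} if $\theta(Q)=\Theta(Q)$. This is the case whenever $\theta(Q)>\theta(\widehat Q)$. By \eqref{nd} a dominant cube is doubling, so
\begin{equation}\label{dom}
\mu(Q)\approx\theta(Q)\ell(Q)\qquad\text{if $Q$ is dominant.}
\end{equation}

\begin{lemma}\label{lembd}
For every cube $S$,
$$
\iiint_{z_1\in S,\ \{z_2,z_3\}\not\subset S}L^{-2}\min(1,\ell(S)/s_1)\,d\mu^3\lesssim\theta(S)^2\mu(S).
$$
\end{lemma}

\begin{proof}
Write $\ell=\ell(S)$. Where $L\ge\ell$, the integrand is at most
$$
C\ell\,(\ell+|z_1-z_2|)^{-3/2}(\ell+|z_1-z_3|)^{-3/2},
$$
and \eqref{tail} gives the required bound. Let $J(S)$ be the integral of $L^{-2}$ over the remaining triples, those with $L<\ell$. We show that $J(S)\lesssim\Theta(S)^2\mu(S)$.

Suppose first that $S$ is doubling. If $L<2^{-j}\ell$, all three vertices lie in $N(S,2^{-j})$. By \eqref{thin},
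$$
J(S)\lesssim\sum_{j\ge0}4^j\ell^{-2}\,2^{-27j/10}\mu(B_S)^3\lesssim\Theta(S)^2\mu(S).
$$

In general, fix $z_1\in S$. Let $S=P_0\supset P_1\supset\cdots$ be the successive cubes containing $z_1$, and let $P_i$ be the first doubling one ($i=\infty$ if there is none). By \eqref{nd}, $\Theta(P_k)\le A_0^{-k}\Theta(S)$ for $k<i$, and $\Theta(P_i)\le A_0\Theta(S)$. The pairs $(z_2,z_3)$ with $\ell(P_{k+1})\le L<\ell(P_k)$ contribute $O(\Theta(P_k)^2)$ to the inner integral. The sum over $k<i$ is $O(\Theta(S)^2)$. The triples with $L<\ell(P_i)$ are counted in $J(P_i)$. Since the maximal doubling cubes in $S$ are disjoint, the first case completes the proof.
\end{proof}

For a family $\mathcal S$ of cubes, put $\Sigma(\mathcal S):=\sum_{S\in\mathcal S}\theta(S)^2\mu(S)$. If $\mathcal S$ is a finite partition of a cube, the \emph{approximating measure} is
$$
\nu_{\mathcal S}:=\sum_{S\in\mathcal S}\mu(S)\,\omega_{D_S},\qquad D_S:=B(z_S,\ell(S)/100).
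$$
For distinct $S,S'\in\mathcal S$ we have $z_{S'}\notin B(S)$, and so
\begin{equation}\label{sep}
|z_S-z_{S'}|\ge\max(\ell(S),\ell(S')).
\end{equation}

\begin{lemma}\label{lemcut}
For any kernel $K$ and any finite partition $\mathcal S$ of a cube $R$ into cubes,
$$
\E_K(\mu\lfloor R)=\E_K(\nu_{\mathcal S})+\sum_{S\in\mathcal S}\E_K(\mu\lfloor S)+O(\Sigma(\mathcal S)).
$$
\end{lemma}

\begin{proof}
We use \eqref{sym}. Triples in a single cube $S$ contribute $\E_K(\mu\lfloor S)$ to the left side. Triples in a single disc $D_S$ contribute $O(\mu(S)^3/\ell(S)^2)=O(\theta(S)^2\mu(S))$ to $\E_K(\nu_{\mathcal S})$.

Now let $z_j\in S_j$ and $z_j'\in D_{S_j}$, where $S_1,S_2,S_3\in\mathcal S$ are not all equal. Then $|z_j-z_j'|\lesssim\ell(S_j)$. We claim that
$$
|p_K(z_1',z_2',z_3')-p_K(z_1,z_2,z_3)|\lesssim L^{-2}\sum\nolimits_j\min(1,\ell(S_j)/s_j).
$$
If $L\ge C\max_j\ell(S_j)$ with $C$ large, this is \eqref{pert}. Otherwise the sum on the right is $\gtrsim1$. By \eqref{sep} the second triple has diameter $\gtrsim L$, so both permutations are $O(L^{-2})$, and the claim holds again. Integrate it and apply Lemma~\ref{lembd}.
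\end{proof}

\section{The packing condition and the end of the proof of Main Lemma}\label{s9}

Assume (f). Fix a large integer $n$; below, $o(1)$ refers to $n\to\infty$ with $\mu$ fixed. Since $\mu$ has bounded density, $\theta(Q)\le C(\mu)\ell(Q)^{1/4}$ and $c^2(\mu)<\infty$. Hence
\begin{equation}\label{last}
\Sigma(\D_n)+\sum_{S\in\D_n}c^2(\mu\lfloor S)=o(1).
\end{equation}

\subsection{The corona decomposition}
Let $\tau\in(0,1)$ be a small constant, to be fixed in Lemma~\ref{lempack}. For $Q\subset R$ put $\theta_R(Q):=\max_{Q\subset P\subset R}\theta(P)$. If $R$ has generation less than $n$, let $\Stop(R)$ consist of the maximal cubes $Q\subsetneq R$ such that
$$
\theta(Q)<\tau\,\theta_R(Q)\qquad\text{or}\qquad Q\in\D_n.
$$
Let $\Root$ be the smallest family which contains $R_0$ and, together with any $R$, contains $\Stop(R)\setminus\D_n$.

We subdivide the tree below each $R\in\Root$ whenever the density doubles. Start with $R\in\Top(R)$. Given $P\in\Top(R)$, let $\Next(P)$ consist of the maximal cubes $Q\subsetneq P$ such that
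$$
\theta(Q)>2\theta(P)\qquad\text{or}\qquad Q\in\Stop(R),
$$
and add $\Next(P)\setminus\Stop(R)$ to $\Top(R)$. Let $\Top:=\bigcup_{R\in\Root}\Top(R)$.

The families $\Stop(R)$ and $\Next(P)$ are finite partitions of $R$ and $P$, and each cube of $\Next(P)$ lies in $\Top\cup\D_n$. By construction,
\begin{equation}\label{comp}
\tau\,\theta(P)\lesssim\theta(Q)\lesssim\theta(P)\qquad\text{if }S\subset Q\subset P\text{ for some }S\in\Next(P).
\end{equation}

\subsection{The packing condition}

\begin{lemma}\label{lempack}
If $\tau$ is small enough, then $\Sigma(\Top)\lesssim\E_K(\mu)+o(1)$.
\end{lemma}

\begin{proof}
The constants in this proof do not depend on $\tau$. For $R\in\Root$ put
$$
m(R):=\sum_{S\in\Stop(R)}\theta_R(S)^2\mu(S),\qquad m:=\sum_{R\in\Root}m(R).
$$
Along the cubes of $\Top(R)$ containing a given $S\in\Stop(R)$, the values of $\theta$ at least double at each step and do not exceed $\theta_R(S)$. Therefore $\Sigma(\Top)\le\frac43m$.

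Let $S\in\Stop(R)$ and suppose that $\theta_R(S)>\theta(R)$. The largest cube $P$ attaining the maximum in $\theta_R(S)$ is dominant, and it is a union of cubes of $\Stop(R)$. By \eqref{dom}, $M\nu_{\Stop(R)}\gtrsim\theta_R(S)$ on $D_S$. So Lemma~\ref{lemstrong} gives
$$
m(R)\lesssim\theta(R)^2\mu(R)+\E_K(\nu_{\Stop(R)}).
$$
Sum over $R$. The identities of Lemma~\ref{lemcut} telescope, and with \eqref{last} we get
$$
m\lesssim\E_K(\mu)+\Sigma(\Root)+o(1).
$$
On the other hand, the stopping rule gives $\Sigma(\Root)\le\theta(R_0)^2\mu(R_0)+\tau^2m$. Since $\diam E<1$, Lemma~\ref{lemstrong} also gives
$$
\theta(R_0)^2\mu(R_0)=\mu(\C)^3\le\int(M\mu)^2d\mu\lesssim\E_K(\mu).
$$
Thus $m\lesssim\E_K(\mu)+\tau^2m+o(1)$. As $m$ is finite, the lemma follows for small $\tau$.
\end{proof}

\subsection{The end of the proof of Main Lemma}
The value of $\tau$ is now fixed, and constants may depend on it.

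\begin{lemma}\label{lemone}
For $P\in\Top$, the measure $\nu:=\nu_{\Next(P)}$ satisfies $c^2(\nu)\lesssim\E_K(\nu)+\theta(P)^2\mu(P)$.
\end{lemma}

\begin{proof}
Let $a>0$ be a small constant depending on $\tau$. Suppose first that all $S\in\Next(P)$ have $\ell(S)>a\ell(P)$. Then $\nu$ has density $O(\mu(P)/\ell(P)^2)$ and is supported in $B_P$. So $|k_\infty*\nu|\lesssim\theta(P)$, and \eqref{sym} gives the claim. In the remaining case we verify the hypotheses of Lemma~\ref{lemreg}.

\emph{Upper bound.} Let $B$ be a disc of radius $r$. If it meets only one $D_S$, then $\nu(B)\lesssim\mu(S)r/\ell(S)\lesssim\theta(P)r$. If it meets several, then by \eqref{sep} all of them have $\ell(S)\lesssim r$. So $\nu(B)\le\mu(P\cap B(z_S,Cr))$ for one such $S$. Apply \eqref{tail} and \eqref{comp} to a cube $Q$ with $S\subset Q\subset P$ and $\ell(Q)\approx\min(r,\ell(P))$. This gives $\nu(B)\lesssim\theta(P)r$. Hence $M\nu\lesssim\theta(P)$.

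\emph{Lower bound.} Let $S\in\Next(P)$ and $S\subset Q\subset P$, with $\ell(Q)\le a\ell(P)$. Let $Q'\supset Q$ attain the maximum in the definition of $\theta(Q)$. Then $Q'$ is dominant, and $\theta(Q)=(\ell(Q)/\ell(Q'))^{1/4}\theta(Q')$. If $Q'\supset P$, we would have $\theta(Q)\le a^{1/4}\theta(P)$, which contradicts \eqref{comp} for small $a$. So $Q'\subset P$, and \eqref{comp} gives $\ell(Q')\approx\ell(Q)$. Since $Q'$ is a union of cubes of $\Next(P)$, \eqref{dom} yields
$$
\nu(B(z_S,C\ell(Q)))\ge\mu(Q')\gtrsim\theta(P)\ell(Q).
$$
In the present case there is such a $Q$ with $\ell(Q)\approx\ell(P)$, so $\theta(P)\ell(P)\lesssim\mu(P)$.

Divide lengths by $\ell:=56C_0\ell(P)$ and masses by $\theta(P)\ell$. By the two bounds and \eqref{sep}, the rescaled measure satisfies the hypotheses of Lemma~\ref{lemreg}, with $\Lambda$ depending only on $\tau$. Scaling back, we get $c^2(\nu)\lesssim\E_K(\nu)+\theta(P)^3\ell(P)$, and the lemma follows.
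\end{proof}

Sum the identities of Lemma~\ref{lemcut} over the partitions $\Next(P)$, $P\in\Top$, once for $k_\infty$ and once for $K$. Together with \eqref{last} and Lemma~\ref{lemone}, this gives
\begin{align*}
c^2(\mu)&\lesssim\sum_{P\in\Top}c^2(\nu_{\Next(P)})+\Sigma(\Top)+o(1)\\
&\lesssim\sum_{P\in\Top}\E_K(\nu_{\Next(P)})+\Sigma(\Top)+o(1)\lesssim\E_K(\mu)+\Sigma(\Top)+o(1).
\end{align*}
By Lemma~\ref{lempack}, $c^2(\mu)\lesssim\E_K(\mu)+o(1)$. Letting $n\to\infty$ proves Main Lemma. \qed

\begin{thebibliography}{CMPT2}

\bibitem[AT]{AT} J. Azzam and X. Tolsa, \emph{Characterization of $n$-rectifiability in terms of Jones' square function: Part II}, Geom. Funct. Anal. 25 (2015).

\bibitem[CT]{CT} A. Chang and X. Tolsa, \emph{Analytic capacity and projections}, J. Eur. Math. Soc. 22 (2020).

\bibitem[CMPT1]{CMPT1} V. Chousionis, J. Mateu, L. Prat and X. Tolsa, \emph{Calder\'on-Zygmund kernels and rectifiability in the plane}, Adv. Math. 231 (2012).

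\bibitem[CMPT2]{CMPT2} V. Chousionis, J. Mateu, L. Prat and X. Tolsa, \emph{Capacities associated with Calder\'on-Zygmund kernels}, Potential Anal. 38 (2013).

\bibitem[Ch]{Ch} P. Chunaev, \emph{A new family of singular integral operators whose $L^2$-boundedness implies rectifiability}, J. Geom. Anal. 27 (2017).

\bibitem[CMT1]{CMT1} P. Chunaev, J. Mateu and X. Tolsa, \emph{Singular integrals unsuitable for the curvature method whose $L^2$-boundedness still implies rectifiability}, J. Anal. Math. 138 (2019).

\bibitem[CMT2]{CMT} P. Chunaev, J. Mateu and X. Tolsa, \emph{A family of singular integral operators which control the Cauchy transform}, Math. Z. 294 (2020); arXiv:1803.02854.

\bibitem[CFKS]{CFKS} H. Cycon, R. Froese, W. Kirsch and B. Simon, \emph{Schr\"odinger operators}, Springer, 1987.

\bibitem[DT]{DT} D. D\c{a}browski and X. Tolsa, \emph{The measures with $L^2$-bounded Riesz transform and the Painlev\'e problem}, preprint, 2024.

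\bibitem[DM]{DM} G. David and P. Mattila, \emph{Removable sets for Lipschitz harmonic functions in the plane}, Rev. Mat. Iberoamericana 16 (2000).

\bibitem[ENV]{ENV} V. Eiderman, F. Nazarov and A. Volberg, \emph{The $s$-Riesz transform of an $s$-dimensional measure in $\R^2$ is unbounded for $1<s<2$}, J. Anal. Math. 122 (2014).

\bibitem[H]{H} P. Huovinen, \emph{A nicely behaved singular integral on a purely unrectifiable set}, Proc. Amer. Math. Soc. 129 (2001).

\bibitem[JN]{JN} B. Jaye and F. Nazarov, \emph{Three revolutions in the kernel are worse than one}, Int. Math. Res. Not. (2018).

\bibitem[J]{J} P. W. Jones, \emph{Rectifiable sets and the traveling salesman problem}, Invent. Math. 102 (1990).

\bibitem[L]{L} J. C. L\'eger, \emph{Menger curvature and rectifiability}, Ann. of Math. 149 (1999).

\bibitem[LL]{LL} C. Levcopoulos and A. Lingas, \emph{There are planar graphs almost as good as the complete graphs and almost as cheap as minimum spanning trees}, Algorithmica 8 (1992).

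\bibitem[Ma]{Ma} P. Mattila, \emph{Geometry of sets and measures in Euclidean spaces}, Cambridge University Press, 1995.

\bibitem[MMV]{MMV} P. Mattila, M. Melnikov and J. Verdera, \emph{The Cauchy integral, analytic capacity, and uniform rectifiability}, Ann. of Math. 144 (1996).

\bibitem[Me]{Me} M. Melnikov, \emph{Analytic capacity: a discrete approach and the curvature of measure}, Sb. Math. 186 (1995).

\bibitem[MV]{MV} M. Melnikov and J. Verdera, \emph{A geometric proof of the $L^2$ boundedness of the Cauchy integral on Lipschitz graphs}, Int. Math. Res. Not. (1995).

\bibitem[NTV]{NTV} F. Nazarov, S. Treil and A. Volberg, \emph{The $Tb$-theorem on non-homogeneous spaces}, Acta Math. 190 (2003).

\bibitem[To1]{T1} X. Tolsa, \emph{Painlev\'e's problem and the semiadditivity of analytic capacity}, Acta Math. 190 (2003).

\bibitem[To2]{T2} X. Tolsa, \emph{Analytic capacity, the Cauchy transform, and non-homogeneous Calder\'on-Zygmund theory}, Progress in Mathematics 307, Birkh\"auser, 2014.

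\end{thebibliography}
\end{document}
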